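# Wall-crossing and the deformations of the c-map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the quaternionic Kähler metrics that share the circle symmetry of a c-map space and approach it faster than any power at its weak-coupling end. They correspond bijectively to convergent solutions of the Kontsevich–Soibelman wall-crossing formula. In one direction this constructs the D-instanton corrected c-map without assuming mutual locality. In the other it shows that there are no further such deformations. The result follows, by the twist construction, from a similar classification of hyperKähler metrics with a rotating symmetry. The latter also applies to Hitchin's metric on moduli spaces of Higgs bundles.

**Contents**

1. Introduction
2. The rigid c-map and its ends
3. Wall-crossing structures
4. HyperKähler ends with a rotating circle symmetry
5. Quaternionic Kähler ends
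6. Higgs bundles
7. Consequences and remaining questions

## 1 Introduction

The c-map of Cecotti, Ferrara and Girardello [CFG], made explicit by Ferrara and Sabharwal [FS], turns a projective special Kähler manifold $S$ into a quaternionic Kähler manifold $Q$. Macia and Swann [MS] describe it in two steps. The rigid c-map of the cone $C$ over $S$ is a hyperKähler manifold $H$ with a rotating circle action, and $Q$ is a twist of $H$. They show that the second step has a single local parameter, which gives the one-loop deformation. Their paper ends with some ways of deforming the construction, and leaves open how these compare with the deformations studied in physics.

The wider question is to find all the deformations. String theory predicts that the c-map metric is the first term of an expansion in instantons. Gaiotto, Moore and Neitzke [GMN] proposed integral equations for the corrections to $H$, with coefficients obeying the wall-crossing formula of Kontsevich and Soibelman [KS1]. Alexandrov, Pioline, Saueressig and Vandoren [APSV] gave the counterpart for $Q$, and Alexandrov, Persson and Pioline [APP] related the two.

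Cortés and Tulli [CT] constructed the corrected quaternionic Kähler metrics rigorously when all charges are mutually local, so that no wall-crossing occurs. On the hyperKähler side there are formal solutions [FGS] and constructions of model geometries [FZ]. All these works start from the instanton data and build a metric.

Our purpose is to construct the metrics for arbitrary convergent data and to prove the converse, which to our knowledge is new. Consider a quaternionic Kähler metric that keeps the circle symmetry of $Q$ and approaches the c-map metric faster than any power of the coupling. We show that it has well-defined instanton numbers. These have the support property, satisfy the wall-crossing formula, and determine the metric. Theorems 4.1 and 5.1 give bijections

$$
\left\{\begin{matrix}\text{quaternionic Kähler}\\ \text{deformations of }Q\end{matrix}\right\}\longleftrightarrow
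\left\{\begin{matrix}\text{hyperKähler}\\ \text{deformations of }H\end{matrix}\right\}\longleftrightarrow
\left\{\begin{matrix}\text{wall-crossing}\\ \text{structures on }S\end{matrix}\right\}
$$

in every dimension and signature. Combined with an estimate of Mochizuki [Mo], this shows that Hitchin's metric, in any rank, is given exactly by equations of Gaiotto–Moore–Neitzke type at infinity in the regular locus.

The argument runs as follows. For the complex structures on the equator of the twistor sphere, $H$ is locally a tube domain in an algebraic torus. Hörmander's estimate gives a deformed structure Darboux charts with values in the same torus. Factorising the changes of chart, as in the classical theory of Stokes matrices, produces the instanton numbers. The complexified circle action, used by Hitchin in [Hi], then carries the charts over the twistor sphere. We control this flow up to the poles and find that the twistor lines solve the integral equations. The notion of convergent stability data, and the idea that such data describe gluings of tori, are due to Kontsevich and Soibelman [KS2].

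## 2 The rigid c-map and its ends

HyperKähler metrics are allowed to be indefinite. On a manifold of dimension $4m$ we collect the three Kähler forms in

$$
\varpi(\zeta)=\zeta^{-1}\sigma+\omega_I-\zeta\bar\sigma,\qquad \sigma=\tfrac1{2i}(\omega_J+i\omega_K),\quad \zeta\in\mathbb C^*. \tag{2.1}
$$

Closed forms $\sigma$ and $\omega_I$, with $\omega_I$ real, define a hyperKähler structure if and only if $(\sigma\wedge\bar\sigma)^m$ is nowhere zero and $\varpi(\zeta)^{m+1}=0$ for all $\zeta$. Indeed, $\ker\sigma$ defines $I$. Expanding the rank condition at $\zeta=0$ shows first that $\omega_I$ has type $(1,1)$ and then that the quaternion relations hold. Closure of the forms gives integrability.

The kernel of $\varpi(\zeta)$ is the $(0,1)$ space of a complex structure $J_\zeta$ in the hyperKähler sphere, with $J_0=I$. On the twistor space [HKLR], $\varpi$ is a holomorphic fibrewise two-form away from $\zeta=0,\infty$.

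We describe conic special Kähler manifolds by their periods, cf. [Fr]. Let $C\to S$ be a holomorphic principal $\mathbb C^*$-bundle with $\dim_{\mathbb C}C=m$. Let $\Gamma$ be a local system of lattices of rank $2m$ on $S$, and let $\varepsilon$ be a flat symplectic form on $V=\operatorname{Hom}(\Gamma,\mathbb R)$. The geometry is given by a holomorphic section $Z$ of $V_{\mathbb C}$ over $C$ such that

$$
Z(\lambda p)=\lambda Z(p),\qquad \varepsilon(dZ,dZ)=0,\qquad x=2\operatorname{Re}Z\ \text{ is a local diffeomorphism}.
$$

Let $H\to C$ be the torus bundle with fibre $V/2\pi\Gamma^*$ and fibre coordinate $\theta$. Regard $\varepsilon$ also as the holomorphic symplectic form $\frac12\varepsilon(dw,dw)$ on the algebraic torus $\mathbb T=V_{\mathbb C}/2\pi i\Gamma^*$. Up to normalisation, the rigid c-map structure divided by the lattice is the *semi-flat* structure

$$
\varpi^{\rm sf}(\zeta)=w^{\rm sf}(\cdot,\zeta)^*\varepsilon,\qquad w^{\rm sf}=\zeta^{-1}Z+i\theta+\zeta\bar Z .
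$$

The circle acts by $R_t(p,\theta)=(e^{it}p,\theta)$, with generator $X$. It is rotating, in the sense that

$$
R_t^*\varpi(\zeta)=\varpi(e^{-it}\zeta). \tag{2.2}
$$

Fix a smooth function $r>0$ on $C$ with $r(\lambda p)=|\lambda|r(p)$. An *end* over an open set $U\subset S$ is a set $\{r>r_0\}\subset H|_U$, where $r_0$ is a continuous function on $U$. We identify objects that agree on a smaller end.

A tensor is *negligible* if its components in the coordinates $(x,\theta)$, and all their derivatives, are $O(r^{-N})$ for every $N$, locally uniformly over $U$. A diffeomorphism between ends is negligible if it differs from the identity by a negligible amount.

**Definition 2.1.** A hyperKähler structure $\varpi$ on an end is *asymptotically semi-flat* if it satisfies (2.2) and its Kähler forms differ negligibly from the semi-flat ones. An *equivalence* of two such structures is a negligible $R_t$-equivariant diffeomorphism carrying one to the other.

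## 3 Wall-crossing structures

Fix $p\in C$ over $b\in S$ and write $Z=Z(p)$. Fix a norm on $\Gamma\otimes\mathbb R$ and the dual norm on $V_{\mathbb C}$. For $\gamma\in\Gamma$ define $\gamma^\sharp\in V$ by $\varepsilon(\gamma^\sharp,v)=v(\gamma)$, and put

$$
e_\gamma(w)=e^{-w(\gamma)},\qquad \xi_\gamma=e_\gamma\gamma^\sharp,\qquad \langle\gamma,\gamma'\rangle=\varepsilon(\gamma^\sharp,\gamma'^\sharp).
$$

The $\xi_\gamma$ are Hamiltonian vector fields on $\mathbb T$, with $[\xi_\gamma,\xi_{\gamma'}]=\langle\gamma,\gamma'\rangle\xi_{\gamma+\gamma'}$.

### 3.1 Maps supported in a sector

A *sector* is a connected union of rays in $\mathbb C^*$ whose closure has angle less than $\pi$. For a sector $\Delta$, let $G(\Delta)$ be the set of formal symplectic maps $T=\mathrm{id}+\sum_{\gamma\ne0}q_\gamma e_\gamma$, with $q_\gamma\in V_{\mathbb C}$, whose non-zero terms satisfy

$$
Z(\gamma)\in\Delta,\qquad |\gamma|\le L|Z(\gamma)|,\qquad |q_\gamma|\le e^{L|\gamma|} \tag{3.1}
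$$

for some constant $L$. We call the last inequality *convergence*.

**Lemma 3.1.** *$G(\Delta)$ is a group. If $\Delta$ is the disjoint union of sectors $\Delta_1$ and $\Delta_2$, then each $T\in G(\Delta)$ is uniquely $T_2\circ T_1$ with $T_i\in G(\Delta_i)$. The constants in (3.1) for the $T_i$ may be chosen independently of the partition.*

*Proof.* Let $\lambda(\gamma)=\operatorname{Re}(e^{-i\varphi}Z(\gamma))$, where $e^{i\varphi}$ bisects $\Delta$. After increasing $L$, the series $q=T-\mathrm{id}$ is supported in the semigroup

$$
\Sigma=\{\gamma\neq0: Z(\gamma)\in\Delta,\ |\gamma|\le L\lambda(\gamma)\},
$$

on which $\lambda$ is proper. The partition splits $\Sigma$ into semigroups $\Sigma_1$ and $\Sigma_2$.

Formal maps supported in $\Sigma$ form a pro-nilpotent group. A factorisation in this group is unique, because the two subgroups meet trivially. A field $q_\gamma e_\gamma$ is symplectic exactly when it is a multiple of $\xi_\gamma$. So the Lie algebra of the symplectic subgroup is the direct sum of the subalgebras given by $\Sigma_1$ and $\Sigma_2$. Induction on $\lambda$ now gives a formal factorisation with symplectic factors.

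For convergence put $\|q\|_t=\sum|q_\gamma|e^{-t\lambda(\gamma)}$. A series converges if and only if this is finite for some $t$, and it then tends to zero as $t\to\infty$. The norm is submultiplicative on scalar series. Hence for $\|y\|_t,\|y'\|_t\le1$,

$$
\|q\circ(\mathrm{id}+y)\|_t\le\|q\|_{t-L},\qquad
\|q\circ(\mathrm{id}+y)-q\circ(\mathrm{id}+y')\|_t\le\|q\|_{t-2L}\|y-y'\|_t .
$$

In particular compositions converge.

Let $\Pi_i$ be the projection onto the terms in $\Sigma_i$, and take $t$ with $\|q\|_{t-2L}\le\frac12$. The equation $y=-\Pi_1\big(q\circ(\mathrm{id}+y)\big)$ has a solution in the unit ball, by contraction, and

$$
T\circ(\mathrm{id}+y)=\mathrm{id}+\Pi_2\big(q\circ(\mathrm{id}+y)\big).
$$

The case $\Sigma_1=\Sigma$ shows that inverses converge. The general case then gives convergence of $T_1=(\mathrm{id}+y)^{-1}$ and of $T_2$. None of the bounds depends on the partition. $\square$

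We always compose with the anticlockwise factors on the left. For a ray $\ell$ we thus have $T=T_{>\ell}\circ T_\ell\circ T_{<\ell}$, and $T$ is the ordered product of its *ray factors* $T_\ell$.

The second inequality in (3.1) shows that moving $p$ slightly changes the arguments of all relevant $Z(\gamma)$ by a uniformly small amount. Hence the ray factors of a fixed $T$ can also be formed at points near $p$.

### 3.2 Stability data

**Definition 3.2.** *Stability data* at $b$ are numbers $n(\gamma)\in\mathbb C$, for $\gamma\in\Gamma_b\setminus\{0\}$, with the following properties.

(i) Reality: $n(-\gamma)=\overline{n(\gamma)}$.

(ii) Support: for some $L$, $n(\gamma)\ne0$ implies $|\gamma|\le L|Z(\gamma)|$.

(iii) Convergence: for every sector $\Delta$, the ordered product $\mathcal K_\Delta$ of the maps
$$\mathcal K_\ell=\exp\sum_{Z(\gamma)\in\ell}n(\gamma)\xi_\gamma,\qquad \ell\subset\Delta,$$
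lies in $G(\Delta)$.

A *wall-crossing structure* on $U$ is a family of stability data $n_b$, $b\in U$, satisfying one further condition.

(iv) Wall-crossing: for each $p_0$ and each ray $\ell_0$ there are an open sector $\Delta\supset\ell_0$ and a fixed $T\in G(\Delta)$ such that, for all $(p,\ell)$ near $(p_0,\ell_0)$, the map $\mathcal K_\ell$ at $p$ is the ray factor $T_\ell$ formed using $Z(p)$.

Condition (iv) is the Kontsevich–Soibelman formula in local form: the ordered product stays fixed while its factors are reordered [KS1, §2.3]. Condition (iii) is the analyticity of [KS2]. In Donaldson–Thomas theory $n(\gamma)$ is $\sum_k\Omega(\gamma/k)/k^2$ up to a sign given by a quadratic refinement.

**Lemma 3.3.** *Two wall-crossing structures that agree at $b$ agree near $b$.*

*Proof.* Let $\Delta'$ be a small open sector about $\ell_0$. For either structure the element in (iv) has the form $T_>\circ\mathcal K_{\Delta'}\circ T_<$, with the same middle factor formed at $p_0$. For $(p,\ell)$ near $(p_0,\ell_0)$, the supports of $T_>$ and $T_<$ remain on their own sides of $\ell$. So $T_\ell$ is the ray factor of this fixed $\mathcal K_{\Delta'}$. Now use compactness of the circle of rays. $\square$

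Say that $b$ is *off the walls* if $\langle\gamma,\gamma'\rangle=0$ whenever $Z(\gamma)$ and $Z(\gamma')$ lie on the same ray. Since $\operatorname{Re}Z$ is a local coordinate system, this holds outside a countable union of proper real-analytic subsets. The first half of the next result goes back to Bridgeland [Br].

**Proposition 3.4.** *Assume (i) and (ii). If $|n(\gamma)|\le e^{L|\gamma|}$ for some $L$, then (iii) holds. Off the walls, the converse is true.*

*Proof.* Under the bound, the fields $\sum_{Z(\gamma)\in\ell}n(\gamma)\xi_\gamma$, $\ell\subset\Delta$, have supremum norms with sum less than $1$ on the tube over a suitable ball of radius $2$ in $V$. Any finite ordered product of their flows moves the central torus by less than $1$. Its Laurent coefficients therefore satisfy a uniform exponential bound. Each coefficient of $\mathcal K_\Delta$ is a coefficient of such a finite product.

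Off the walls we have $\mathcal K_\ell=\mathrm{id}+\sum n(\gamma)e_\gamma\gamma^\sharp$. Cover the circle by three sectors and use the uniformity in Lemma 3.1. $\square$

## 4 HyperKähler ends with a rotating circle symmetry

The main result is the following.

**Theorem 4.1.** *Let $U\subset S$ be open.*

*(i) Every asymptotically semi-flat structure over $U$ determines a wall-crossing structure on $U$.*

*(ii) Every wall-crossing structure on $U$ arises in this way. Any stability data at a single point arise over some neighbourhood of that point.*

*(iii) Two asymptotically semi-flat structures are equivalent if and only if their wall-crossing structures agree. The equivalence is then unique.*

*Each equivalence class has a preferred member, given by the integral equation (4.3). It differs from the semi-flat structure by exponentially small terms.*

We will first extract the data from a metric, then build a metric from the data, and finally compare the two. Throughout, $\delta$ denotes small positive constants.

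### 4.1 Darboux charts

Let $\varpi$ be asymptotically semi-flat and fix $p$ over $b$. An *arc* is a compact interval $A\subset\mathbb R$ of length less than $\pi$, possibly a point. Put

$$
A^\vee=\{z\in\mathbb C:\operatorname{Re}(e^{-i\varphi}z)>0\text{ for all }\varphi\in A\}.
$$

A *neighbourhood of $A$ at infinity* is the part of $H$ where $r$ is large, over an open $\mathbb R_{>0}$-invariant neighbourhood of $\{e^{-i\varphi}p:\varphi\in A\}$.

The vectors $\operatorname{Re}Z$ and $\operatorname{Im}Z$ are independent, because $x$ is a local diffeomorphism. So $w^{\rm sf}(\cdot,1)=x+i\theta$ identifies a thin neighbourhood of this kind with a tube in $\mathbb T$. Its base is a truncated open cone around the planar sector spanned by the vectors $\operatorname{Re}(e^{-i\varphi}Z)$, $\varphi\in A$.

A *chart along $A$* is a map $\Psi$ from such a neighbourhood to $\mathbb T$ with

$$
\Psi^*\varepsilon=\varpi(1)\qquad\text{and}\qquad \Psi-(x+i\theta)\ \text{ negligible}.
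$$

Charts are $J_1$-holomorphic, and they are embeddings after shrinking the domain. We shrink domains freely.

**Lemma 4.2.** *There is a chart along every arc.*

*Proof.* Choose a thin open polyhedral cone $D=\{\lambda_1>0,\dots,\lambda_k>0\}\subset V$ around the planar sector, whose closure contains no line. Then $\lambda=\sum\lambda_i$ is comparable with $|x|$ on $D$. Put $\psi=\sum\lambda_i^{-1}$ and let $\mathcal U$ be the tube over $\{x\in D:\psi<\delta\}$. On $\mathcal U$ the gradient of $\psi$ is bounded, and its Hessian in $x$ is at least a positive multiple of $|x|^{-3}$.

Up to a constant factor, the $J_1$-Levi form of a function $f(x)$ is

$$
\operatorname{Hess}f(v,v)+\operatorname{Hess}f(J_1v,J_1v)+O\big(|\partial J_1|\,|df|\,|v|^2\big).
$$

Here $J_1$ differs negligibly from the constant complex structure of the tube. Hence, for $\delta$ small, the following hold.

- The function $|x|^2-\log(\delta-\psi)$ is a strictly plurisubharmonic exhaustion, so $(\mathcal U,J_1)$ is Stein.
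- For any concave $\chi$ with $0\le\chi'\le1$, the Levi form of $\phi=\psi-\chi(\lambda)$ is at least a positive multiple of $|x|^{-3}$.

The $V_{\mathbb C}$-valued form $\alpha=\bar\partial(x+i\theta)$ is negligible and $\bar\partial$-closed. Take $\chi(\lambda)=\sum_j\log(1+\lambda/t_j)$, with $t_j$ increasing so fast that $\sum t_j^{-1}\le1$ and

$$
\int_{\mathcal U}|x|^3|\alpha|^2e^{\chi(\lambda)}<\infty .
$$

Such $t_j$ can be chosen inductively by dominated convergence. The weight $e^{\chi}$ grows faster than every power.

The canonical bundle is trivialised by $\varpi(1)^m$, whose volume form is comparable with $dx\,d\theta$. Hörmander's theorem for top-degree forms on a Stein manifold [De, Ch. VIII] therefore gives $u$ with

$$
\bar\partial u=\alpha,\qquad \int|u|^2e^{-\phi}\le\int|\alpha|^2_{i\partial\bar\partial\phi}\,e^{-\phi}<\infty .
$$

Elliptic estimates on unit balls show that $u$ is negligible over smaller cones. Thus $\Psi_0=x+i\theta-u$ is a holomorphic embedding there.

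In the coordinates $\Psi_0$ we have $\varpi(1)=\varepsilon+\eta$, where $\eta$ is a closed, holomorphic, negligible two-form. Choose $v$ inside the smaller cone, which we may take convex. Then

$$
-\int_0^\infty(v\lrcorner\,\eta)(w+tv)\,dt
$$

is a holomorphic negligible primitive of $\eta$. Moser's vector fields for the path $\varepsilon+t\eta$ are consequently holomorphic and negligible. Their flow exists up to time one on a smaller tube and corrects $\Psi_0$ to a chart. $\square$

**Lemma 4.3.** *Let $\Psi$ be a chart along $A$. The charts along $A$ are exactly the maps $T\circ\Psi$ with $T\in G(\Delta)$ for some closed sector $\Delta\subset A^\vee$.*

*Proof.* A change of chart is a symplectic map $\mathrm{id}+q$, with $q$ holomorphic and negligible on a tube. Its Laurent coefficients satisfy

$$
|q_\gamma|\le e^{x(\gamma)}\sup_\theta|q(x+i\theta)|
$$

for every $x$ in the base. Letting $x$ tend to infinity along rays, we see that $q_\gamma=0$ unless $x(\gamma)>0$ on the whole open cone. For the remaining $\gamma$ we have $\operatorname{Re}(e^{-i\varphi}Z(\gamma))\ge\delta|\gamma|$ for all $\varphi\in A$. This gives the support conditions, and any fixed $x$ gives convergence.

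Conversely, for $T\in G(\Delta)$ we have $x(\gamma)\ge\delta|x||\gamma|$ on a thin cone. So the series converges for large $|x|$ and is exponentially small. $\square$

### 4.2 The instanton numbers

We label rays by their arguments. Given a ray $\beta$, choose charts $\Psi_-$ along $[\beta-\frac\pi2,\beta]$ and $\Psi_+$ along $[\beta,\beta+\frac\pi2]$. Along the one-point arc $\{\beta\}$ we have $\Psi_+=T\circ\Psi_-$, by Lemma 4.3. Define

$$
\mathcal K_\beta=T_\beta,\qquad \Psi_\beta=T_{<\beta}\circ\Psi_-=(T_{>\beta}\circ T_\beta)^{-1}\circ\Psi_+ .
$$

The two expressions together make $\Psi_\beta$ a chart along every arc inside $(\beta-\frac\pi2,\beta+\frac\pi2)$.

Another choice of $\Psi_-$ multiplies $T$ on the right by a map supported strictly clockwise of $\beta$. Another choice of $\Psi_+$ multiplies it on the left by a map supported strictly anticlockwise. Hence neither $\mathcal K_\beta$ nor $\Psi_\beta$ depends on the choices.

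Define $n_b$ by $\log\mathcal K_\beta=\sum n_b(\gamma)\xi_\gamma$, with $n_b(\gamma)=0$ when $Z(\gamma)=0$. Changing $p$ over $b$ rotates arcs and rays together, so $n_b$ depends only on $b$.

*Proof of Theorem 4.1(i).* For $\beta<\beta'<\beta+\frac\pi2$, take $\Psi_-$ along $[\beta-\frac\pi2,\beta']$ and $\Psi_+$ along $[\beta,\beta'+\frac\pi2]$. This one pair serves for all rays in $[\beta,\beta']$. So $\mathcal K_{[\beta,\beta')}$ is a factor of the corresponding $T$, and

$$
\Psi_{\beta'}=\mathcal K_{[\beta,\beta')}\circ\Psi_\beta\qquad\text{along }[\beta,\beta'].\tag{4.1}
$$

Finitely many such intervals cover the circle. Support and convergence now follow from Lemma 3.1.

A chart along $A$ at $p$ is also a chart along $A$ at all nearby points. The same $T$ therefore computes the ray factors there, which is the wall-crossing condition.

Finally put $\tau(w)=-\bar w$. Since $R_\pi^*\varpi(1)=\varpi(-1)=\overline{\varpi(1)}$, the map $\tau\Psi R_\pi$ is a chart along $A+\pi$ whenever $\Psi$ is a chart along $A$. Thus

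$$
\Psi_{\beta+\pi}=\tau\Psi_\beta R_\pi,\qquad \mathcal K_{\beta+\pi}=\tau\mathcal K_\beta\tau. \tag{4.2}
$$

Conjugation by $\tau$ sends $n\xi_\gamma$ to $\bar n\xi_{-\gamma}$, which gives reality. $\square$

### 4.3 The integral equation

Now start from stability data $n$ at $b$. We use the equation of [GMN], with the rays gathered into sectors.

For $j$ modulo $16$, put $\beta_j=j\pi/8$ and $\Delta_j=[\beta_j,\beta_{j+1})$. Let $\ell_j$ be the bisector of $\Delta_j$, oriented outwards, and write $\mathcal K_j=\mathcal K_{\Delta_j}=\mathrm{id}+k_j$. Put $s=\log|\zeta|$. Let $\mathcal B$ be the Banach space of bounded $\frac12$-Hölder $V_{\mathbb C}$-valued functions of $s$ on the sixteen rays. For $f$ with $f\cosh s\in\mathcal B$, set

$$
(\mathcal Cf)(\zeta)=\frac1{4\pi i}\sum_j\int_{\ell_j}\frac{\zeta'+\zeta}{\zeta'-\zeta}\,f_j(\zeta')\,\frac{d\zeta'}{\zeta'} .
$$

By the Plemelj–Privalov theorem, $\mathcal Cf$ is bounded and holomorphic off the rays. Its boundary values lie in $\mathcal B$ and have norm $O(\|f\cosh s\|)$. It jumps by $f_j$ when $\ell_j$ is crossed anticlockwise, and it has opposite limits at $0$ and $\infty$. By Liouville's theorem these properties characterise it.

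Consider

$$
W=w+\mathcal Cf,\qquad f_j=k_j(W_j)|_{\ell_j},\qquad w=\zeta^{-1}z+i\theta+\zeta\tilde z, \tag{4.3}
$$

where $W_j$ is the branch of $W$ between $\ell_{j-1}$ and $\ell_j$. The jump condition says $W_{j+1}=\mathcal K_j(W_j)$ on $\ell_j$. We treat $z,\theta,\tilde z$ as independent complex parameters, with

$$
|z-\rho Z(p)|<\delta\rho,\qquad |\tilde z-\rho\overline{Z(p)}|<\delta\rho,\qquad|\operatorname{Im}\theta|<1,\qquad \rho\text{ large}.
$$

On $\ell_j$, every $\gamma$ in the support of $k_j$ satisfies

$$
\operatorname{Re}w(\gamma)\ge\delta\rho|\gamma|\cosh s. \tag{4.4}
$$

So the Hölder norm of $e_\gamma(w)\cosh s$ is $O(e^{-\delta\rho|\gamma|/2})$. Hölder functions form a Banach algebra, so $\|e^{-v(\gamma)}\|\le e^{|\gamma|}$ for $v$ in the unit ball of $\mathcal B$.

Send $v$ to the clockwise boundary values of $\mathcal C\big(k(w+v)\big)$. By (3.1), this map and its Lipschitz constant on the unit ball are exponentially small in $\rho$. Hence (4.3) has a unique solution whose clockwise boundary values differ from $w$ by an element of that ball. We call it the *small solution*. It depends holomorphically on the parameters. Cauchy's estimates show that $W-w$ and all its parameter derivatives are exponentially small, uniformly in $\zeta$.

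**Proposition 4.4.** *Put $(z,\theta,\tilde z)=(Z,\theta,\bar Z)$ in the small solution. Then $\varpi^n(\zeta)=W(\cdot,\zeta)^*\varepsilon$ defines an asymptotically semi-flat structure near $b$, whose stability data at $b$ are $n$.*

*Proof.* The maps $\mathcal K_j$ are symplectic, so $\varpi^n$ has no jumps and is holomorphic in $\zeta\in\mathbb C^*$. Near $0$ we have $dW=\zeta^{-1}dZ+O(1)$. Since $\varepsilon(dZ,dZ)=0$, the pole of $\varpi^n$ there is at most simple. The same holds at $\infty$.

Reality of $n$ gives $\mathcal K_{j+8}=\tau\mathcal K_j\tau$. Uniqueness then gives $W(-1/\bar\zeta)=\tau W(\zeta)$, so $\varpi^n$ has the form (2.1). It is closed, and $(\varpi^n)^{m+1}=0$ because $\dim_{\mathbb C}\mathbb T=2m$. It is exponentially close to $\varpi^{\rm sf}$ with all derivatives. It is therefore hyperKähler for large $r$.

For positive $\lambda$ near $1$, the substitution $(z,\tilde z,\zeta)\mapsto(\lambda z,\lambda^{-1}\tilde z,\lambda\zeta)$ preserves (4.3), and so preserves $W$. By holomorphy this remains true for complex $\lambda$ near $1$. Hence

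$$
W(R_th,e^{it}\zeta)=W(h,\zeta) \tag{4.5}
$$

for small $t$. Thus (2.2) holds near the ray through $p$. The circle action then extends $\varpi^n$ to an end over a neighbourhood of $b$.

Using the jump relations, continue $W_j$ across successive rays. On any closed subsector of $|\arg\zeta-\beta_j|<\frac\pi2$, the products of the $\mathcal K_i^{\pm1}$ involved converge for $r$ large. Therefore $\Psi_j(R_{-\varphi}h)=W_j(h,e^{i\varphi})$ is a chart along every arc in that range. For a ray $\ell\subset\Delta_j$ we may take $\Psi_-=\Psi_{j-1}$ and $\Psi_+=\Psi_{j+1}$. Then $T=\mathcal K_j\circ\mathcal K_{j-1}$, whose ray factor $T_\ell$ is the prescribed one. $\square$

### 4.4 Recovering the metric

Return to an arbitrary asymptotically semi-flat $\varpi$. Its charts concern only the complex structure $J_1$. We now spread them over the twistor sphere.

**Lemma 4.5.** *Let $\Psi$ be a chart along $A$. For $h$ in a neighbourhood of the arc $\{0\}$ at infinity, the function $W(h,e^{i\varphi})=\Psi(R_{-\varphi}h)$ extends holomorphically to all $\zeta$ with $\arg\zeta$ near $A$. The extension satisfies (4.5) and $W(\cdot,\zeta)^*\varepsilon=\varpi(\zeta)$. Moreover $(W-w^{\rm sf})/\cosh s$ is negligible, uniformly in $\zeta$.*

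*Proof.* Write $\zeta=e^{s+i\varphi}$. By (2.2), the field $X+\partial_\varphi$ acts holomorphically on the twistor space and preserves $\varpi$. So does its companion

$$
\Xi=\partial_s-J_\zeta X,
$$

and the two generate a local holomorphic action. Move $(h,\zeta)$ to the fibre $\zeta=1$ by first rotating and then following $\Xi$. Let $W(h,\zeta)$ be the value of $\Psi$ at the endpoint. Wherever it is defined, $W$ is holomorphic and invariant, and it pulls $\varepsilon$ back to $\varpi(\zeta)$. It remains to control the flow.

After rotating, we start with $\zeta=e^{s_0}$ at a point with coordinate $x_0$. The function $w^{\rm sf}$ is constant along $\Xi^{\rm sf}$. Its differential along $H$ is $O(\cosh s)$, and $\Xi-\Xi^{\rm sf}$ is negligible uniformly in $\zeta$. Along the flow of $\Xi$ we therefore have

$$
\Big|\frac{d}{ds}w^{\rm sf}\Big|=O\big(|x|^{-N}\cosh s\big),\qquad \operatorname{Re}w^{\rm sf}=x\cosh s .
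$$

As long as $x\cosh s$ stays within $\delta|x_0|\cosh s_0$ of its initial value, $x$ stays in a thin cone about $x_0$, and

$$
|x|\ge\tfrac12|x_0|\cosh s_0/\cosh s .
$$

Since $\int_0^{|s_0|}\cosh s\,ds\le\cosh s_0$, the total change of $w^{\rm sf}$ is then $O(|x_0|^{-N}\cosh s_0)$. For $|x_0|$ large this improves the assumed bound. So the flow reaches $s=0$, at a point in the domain of $\Psi$, and

$$
W-w^{\rm sf}=O(r^{-N}\cosh s).
$$

For derivatives, note that $\bar\partial_{J_\zeta}(W-w^{\rm sf})=-\bar\partial_{J_\zeta}w^{\rm sf}$. The right side is $\cosh s$ times a negligible form. Apply elliptic estimates on unit balls, which are uniform in $\zeta$ because the twistor sphere is compact. $\square$

**Proposition 4.6.** *Let $n$ be the stability data of $\varpi$ at $b$. Near $b$ there is a negligible equivariant diffeomorphism $\Theta$ with $\Theta^*\varpi^n=\varpi$. The maps $\Theta$ obtained at different points $b$ agree on overlaps. For the structures of Proposition 4.4, $\Theta$ is the identity.*

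*Proof.* Apply Lemma 4.5 to the charts $\Psi_{\beta_j}$ of §4.2. This gives branches $W_j$, and (4.1) gives $W_{j+1}=\mathcal K_j(W_j)$ near $\ell_j$. By the estimate of that lemma, (4.4) holds for $W_j$ on a narrow sector about $\ell_j$. So for $f_j=k_j(W_j)$, the function $f\cosh s$ is exponentially small in $\mathcal B$, with all its derivatives along $H$.

The function $W-w^{\rm sf}-\mathcal Cf$ has no jumps and is $O(r^{-N}\cosh s)$. It is therefore a combination of $\zeta^{-1}$, $1$ and $\zeta$ with negligible coefficients. By (4.2), the relation $W(-1/\bar\zeta)=\tau W(\zeta)$ holds on $|\zeta|=1$, and hence everywhere. We conclude that

$$
W=\zeta^{-1}Z'+i\theta'+\zeta\overline{Z'}+\mathcal Cf,
$$

where $\theta'$ is real and $Z'-Z$, $\theta'-\theta$ are negligible. In other words, $W$ is the small solution of (4.3) with parameters $(Z',\theta',\overline{Z'})$.

Writing $\kappa=(\mathcal Cf)(0)$, we have

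$$
W-\zeta^{-1}Z'\to i\theta'+\kappa\quad(\zeta\to0),\qquad
W-\zeta\overline{Z'}\to i\theta'-\kappa\quad(\zeta\to\infty). \tag{4.6}
$$

Together with (4.5), this gives $XZ'=iZ'$ and $X\theta'=0$.

We must show that $Z'$ takes values in the cone $Z(C)$. It is the limit of $\zeta W$ as $\zeta\to0$, so it is $I$-holomorphic. Hence $EZ'=Z'$ for $E=-IX$. The field $E$ differs negligibly from the Euler field. Its trajectory $h_t=(p_t,\theta_t)$ from $h$ therefore exists for all $t\ge0$, and $e^{-t}p_t$ converges to a point $p'\in C$. Thus

$$
Z'(h)=e^{-t}Z'(h_t)=\lim_{t\to\infty}e^{-t}Z(p_t)=Z(p').
$$

Put $\Theta(h)=(p',\theta')$ and extend by equivariance. Then $\Theta$ is negligible, and

$$
\Theta^*\varpi^n(\zeta)=W(\cdot,\zeta)^*\varepsilon=\varpi(\zeta).
$$

The limits (4.6) along any one ray determine $\Theta$. A change of chart replaces $W$ by $T(W)$, and $T(W)-W\to0$ at both ends of the ray. So any chart may be used, and $\Theta$ does not depend on $b$. For the structures of Proposition 4.4, use the charts $\Psi_j$ from its proof. Their extensions are the original branches $W_j$, so $Z'=Z$ and $\theta'=\theta$. $\square$

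*Proof of Theorem 4.1(ii) and (iii).* The statement about a single point is Proposition 4.4.

Let $(n_b)$ be a wall-crossing structure on $U$. For each $b_0$, the structure $\varpi^{n_{b_0}}$ has data $n_b$ at all $b$ in some neighbourhood of $b_0$, by Lemma 3.3. Its map $\Theta$ is the identity. So Proposition 4.6 shows that it equals $\varpi^{n_b}$ near each such $b$. These local structures therefore agree on overlaps. Using a locally finite cover, they patch to a structure on an end over $U$. This proves (ii) and defines the preferred member.

If $\varpi_1$ and $\varpi_2$ have the same wall-crossing structure, then $\Theta_2^{-1}\circ\Theta_1$ is an equivalence. Conversely, an equivalence carries charts to charts, so it preserves the $n_b$. It also carries each $\Psi_\beta$ to the corresponding $\Psi_\beta$, which determines it uniquely. $\square$

## 5 Quaternionic Kähler ends

Assume now that $\|X\|^2$ is nowhere zero for the semi-flat metric. Put $\tilde X=-X$, so that $L_{\tilde X}\omega_J=\omega_K$. Let $\mu$ satisfy $d\mu=\tilde X\lrcorner\,\omega_I$, taking $\mu=\frac12\|X\|^2$ in the semi-flat case.

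We recall the twist from [MS, Theorem 4.1 and Corollary 4.2]. Fix constants $k,B\ne0$ and $c$, and put

$$
F=k(d\tilde X^\flat+\omega_I),\qquad a=k(\|X\|^2-\mu+c),\qquad
g_N=\frac B{\mu-c}\,g-\frac B{(\mu-c)^2}\sum_{A=1,I,J,K}\big((AX)^\flat\big)^2 .
$$

Then $da=-\tilde X\lrcorner\,F$. Let $P\to H$ be a circle bundle with generator $Y$ and a connection $\eta$ of curvature $F$. Let $X'$ be the horizontal lift of $\tilde X$ plus $aY$. Where $a$ and $\mu-c$ are non-zero, the metric $g_N$ on $\ker\eta$ descends to a quaternionic Kähler metric on $P/\langle X'\rangle$, for which $Y$ is Killing.

The inverse construction is that of Haydys [Ha]; see [ACDM, §§1–2] for arbitrary signature. Let $\mathcal Q$ be the quaternionic structure. The moment section $\nu$ of $Y$ is a constant multiple of the $\mathcal Q$-component of $\nabla Y$. Where $\nu\ne0$, one recovers $P$ as the circle bundle of frames $(I,J,K)$ with $I$ in the direction of $\nu$. The field $X'$ rotates the frames, and $Y$ acts by its natural lift. Divide the three connection forms of $\mathcal Q$ by $|\nu|$. Up to constants, their exterior derivatives are the pull-backs of the Kähler forms of $P/\langle Y\rangle$.

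Fix twist data for the semi-flat structure on an end over $U$, with $X'$ of period $2\pi$, and put $Q=P/\langle X'\rangle$. If $\varepsilon$ is rational and $U$ is contractible, such data exist for every $c$. Indeed, one chooses $k$ to make the periods of $F$ integral, and then adjusts $\eta$ by a flat connection so that $X'$ closes up.

The space $Q$ is the c-map space with one-loop parameter $c$, divided by a Heisenberg lattice. Its weak-coupling end is $r\to\infty$. In the usual Lorentzian signature for $C$, its metric is positive definite there for the appropriate sign of $B$.

Both $|a|$ and $|\mu-c|$ are comparable with $r^2$. The model geometries on $H$, $P$ and $Q$ are therefore related by factors of polynomial growth, and "negligible" has the same meaning on all three.

**Theorem 5.1.** *Consider the quaternionic Kähler structures $(g,\mathcal Q)$ on ends of $Q$ over $U$ that are $Y$-invariant and differ negligibly from the c-map structure. Modulo negligible $Y$-equivariant diffeomorphisms, they are in natural bijection with the wall-crossing structures on $U$. Each is equivalent to the twist of a solution of (4.3), and so approaches the c-map metric exponentially fast in suitable coordinates.*

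*Proof.* By Theorem 4.1, it suffices to match these structures with asymptotically semi-flat ones. A closed negligible form has a negligible primitive, obtained by integrating inwards from infinity along the dilations. This primitive is $R_t$-invariant if the form is.

Let $\varpi_1$ be asymptotically semi-flat. Choose its moment map $\mu_1$ negligibly close to $\mu$. Its twist data satisfy $F_1=F+d\vartheta$, with $\vartheta$ negligible and invariant. Give the same bundle $P$ the connection $\eta_1=\eta+\vartheta$. Then

$$
d(a_1-a)=-\tilde X\lrcorner\,d\vartheta=d\big(\vartheta(\tilde X)\big).
$$

Both functions decay, so $a_1=a+\vartheta(\tilde X)$. The horizontal lift of $\tilde X$ changes by $-\vartheta(\tilde X)Y$, and hence $X'$ is unchanged. The twist of $\varpi_1$ thus lives on the same space $Q$. The formula for $g_N$ shows that it differs negligibly from the c-map structure.

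Two choices of $\vartheta$ differ by the differential of a negligible invariant function, so they give equivalent twists. An equivalence of hyperKähler structures lifts equivariantly to $P$, by parallel transport along short semi-flat geodesics. It carries one admissible connection to another. So equivalent hyperKähler structures have equivalent twists.

Conversely, let $(g_1,\mathcal Q_1)$ be as in the statement. Its scalar curvature is constant, and so equals that of the model. The model moment section has length comparable with $r^{-2}$. Hence the moment section $\nu_1$ is nowhere zero on a smaller end.

The oriented planes $\nu_1^\perp\subset\mathcal Q_1$ and $\nu^\perp\subset\mathcal Q$ are negligibly close in $\operatorname{End}TQ$. Project one onto the other, take the complex-linear part and normalise. This identifies the new frame bundle with $P$, equivariantly for both $X'$ and $Y$. The inverse construction now gives a hyperKähler structure on $P/\langle Y\rangle=H$, with the same rotating action.

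Its Kähler forms, moment map and twist connection are obtained from $(g_1,\mathcal Q_1,Y)$ by differentiation, algebraic operations and division by quantities of polynomial size. They therefore differ negligibly from those of the model. Equivalences lift to frames and descend to $H$. Since the two constructions are mutually inverse, they give the required bijection. $\square$

## 6 Higgs bundles

Theorem 4.1 applies to metrics for which no twistor coordinates are known in advance. In the definite case it can be enough to check the decay without derivatives.

**Lemma 6.1.** *Suppose the semi-flat metric is positive definite. Let $\varpi$ be a hyperKähler structure on an end that satisfies (2.2) and has $\sigma=\sigma^{\rm sf}$. If $|g-g^{\rm sf}|=O(e^{-\delta r})$ locally uniformly over $U$, then $\varpi$ is asymptotically semi-flat.*

*Proof.* The two metrics are Ricci-flat, uniformly equivalent, and Kähler for the same complex structure. The semi-flat metric has bounded geometry on the end, locally uniformly over $U$. Interior estimates of Calabi type [SW] then bound all derivatives of $g$ on unit balls. Interpolating with the assumed decay gives exponential decay of each derivative of $g-g^{\rm sf}$. $\square$

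Consider the moduli space of stable Higgs bundles of fixed rank and degree zero on a compact Riemann surface of genus at least two. Its *regular locus* is the part where the spectral curve is smooth. With the Hitchin section as origin, this is a torus bundle as in §2. The lattice $\Gamma$ is the first homology of the spectral curve, and $Z$ is a constant multiple of the period map of the tautological one-form. The action $R_t$ multiplies the Higgs field by $e^{it}$. Finite stabilisers are dealt with by taking $C=\mathbb C^*\times S$ for a local slice $S$.

Hitchin's metric and the semi-flat metric have the same form $\sigma$. Following work of Mazzeo, Swoboda, Weiss and Witt [MSWW], Dumas and Neitzke [DN], and Fredrickson [Fd], Mochizuki [Mo] proved that their difference decays exponentially as the Higgs field is scaled. We use this estimate in its locally uniform form: on the dilate by $t$ of a compact subset of the regular locus, $|g-g^{\rm sf}|=O(e^{-\delta t})$. Lemma 6.1 and Theorem 4.1 give the following.

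**Corollary 6.2.** *In every rank, Hitchin's metric determines a wall-crossing structure on the regular part of the Hitchin base. Near infinity, after a negligible change of coordinates, the metric is exactly the one given by (4.3) for these data.* $\square$

This is the structural part of the proposal of Gaiotto, Moore and Neitzke for these spaces. Their proposal also says that the $n(\gamma)$ come from integer counts of BPS states. We do not prove that.

## 7 Consequences and remaining questions

(i) *The size of the deformation space.* At a single point $b$, choose any function $n$ with reality, the support property and an exponential bound. By Proposition 3.4 and Theorems 4.1 and 5.1, it defines a quaternionic Kähler end near $b$. Distinct functions give inequivalent ends. The charges need not be mutually local. If $b$ is off the walls, this lists all the deformations near $b$ in the sense of Theorem 5.1.

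(ii) *The leading correction.* Suppose $n\neq0$, and let $M$ be the least value of $|Z(p)(\gamma)|$ with $n(\gamma)\ne0$. For the preferred structure, (4.6) gives $\sigma=\sigma^{\rm sf}+\varepsilon(dZ,d\kappa)$. At the point $\rho p$,

$$
\kappa=\frac1{2\pi i}\sum_{|Z(p)(\gamma)|=M}n(\gamma)\,K_0(2\rho M)\,e^{-i\theta(\gamma)}\gamma^\sharp+O\big(e^{-(2M+\delta)\rho}\big),
$$

where $K_0$ is the modified Bessel function. To see this, replace $W$ by $w$ in the jumps of (4.3). The error is $O(e^{-3M\rho})$, because $4\cos(\pi/16)>3$. Then rotate the contour of each term to the ray of $Z(\gamma)$. A sum of two or more charges in one $\Delta_j$ has $|Z|>M$, so the terms of least mass have coefficient $n(\gamma)\gamma^\sharp$. Thus, in the preferred coordinates, the exact rate of decay is always twice the modulus of a period.

(iii) *An obstruction from growth.* Off the walls, the instanton numbers of any metric in Theorem 5.1 grow at most exponentially. For compact Calabi–Yau threefolds, black hole entropy suggests growth like $\exp(\mathrm{const}\,|\gamma|^2)$. Numbers growing that fast are not the instanton numbers of any quaternionic Kähler end in Theorem 5.1. This agrees with the heuristic argument of Pioline and Vandoren [PV] that five-brane corrections, which break the symmetry $Y$, are needed to make sense of the D-instanton series.

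(iv) *What is not covered.* Our proof uses the circle symmetry essentially, in Lemma 4.5, and says nothing about deformations that break it. The classification also concerns ends only. Which wall-crossing structures give metrics that extend to complete manifolds remains open.
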